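# Interfaces in quenched disorder have a velocity: stochastic homogenization of equations depending on $u/\varepsilon$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the quenched Edwards–Wilkinson equation $u_t=\Delta u+f(x,u)$ has a deterministic asymptotic velocity, and homogenizes, whenever $f$ is a bounded Lipschitz stationary field with finite range of dependence. This holds in every dimension, for every slope and every driving force, including the depinning threshold. We prove the same for the quenched KPZ equation and for coercive first-order equations $u_t+H(x/\varepsilon,u/\varepsilon,Du)=0$, where $H$ need not be convex in $Du$ or monotone in $u$. In the first-order case, finite range of dependence cannot be replaced by mixing, even for convex $H$. The main tool is a coarse-grained version of the implicit Lax–Oleinik formula of Ni, Wang and Yan.

## 1. Introduction

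### 1.1. Results

Let $n\ge1$ and $\sigma\in\{0,1\}$. For Lipschitz $\varphi$, consider
$$u^\varepsilon_t-\sigma\varepsilon\Delta u^\varepsilon+H\Big(\frac x\varepsilon,\frac{u^\varepsilon}\varepsilon,Du^\varepsilon\Big)=0\quad\text{in }\mathbb R^n\times(0,\infty),\qquad u^\varepsilon(\cdot,0)=\varphi. \tag{1.1}$$
Here $H$ is a random continuous function. For a Borel set $U\subset\mathbb R^{n+1}$, let $\mathcal F(U)$ be the $\sigma$-algebra generated by the values $H(x,u,p)$ with $(x,u)\in U$. We assume:

- **(P1)** The law of $H$ is invariant under translations of $(x,u)$.
- **(P2)** $\mathcal F(U)$ and $\mathcal F(U')$ are independent if $\operatorname{dist}(U,U')>1$.

Other finite ranges of dependence, and other positive viscosities, reduce to these by scaling. We treat three classes of equations. All bounds in them are deterministic.

- **(EW)** $\sigma=1$ and $H=-f(x,u)$, where $|f|\le K$ and $\operatorname{Lip}f\le K$.
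- **(KPZ)** $\sigma=1$ and $H=\lambda|p|^2-f(x,u)$, where $\lambda\neq0$ and $f$ is as in (EW).
- **(HJ)** $\sigma=0$. The function $H$ is $K$-Lipschitz in $u$, and is bounded and Lipschitz on each set $\{|p|\le L\}$. It satisfies $H\ge\theta(|p|)$ for a nondecreasing $\theta$ tending to $+\infty$. It is either $K$-Lipschitz in $p$ or convex in $p$.

A standard example is $f(x,u)=F_0-\max_i\phi((x,u)-z_i)$. Here $F_0$ is a driving force, $\{z_i\}$ is a Poisson process of any intensity, and $\phi\ge0$ is a compactly supported Lipschitz obstacle.

Write $\ell_p(x)=p\cdot x$. Let $\ell_p+v_p$ denote the solution of (1.1) with $\varepsilon=1$ and $\varphi=\ell_p$.

**Theorem 1.** *Assume (P1), (P2) and one of (EW), (KPZ), (HJ). There is a deterministic locally Lipschitz function $V:\mathbb R^n\to\mathbb R$ with the following properties.*

1. *For every $p$,*
$$\frac1t\sup_{|x|\le t}|v_p(x,t)-tV(p)|\longrightarrow0\qquad(t\to\infty)$$
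*in probability and in $L^q$ for every $q<\infty$.*
2. *For every Lipschitz $\varphi$, $u^\varepsilon$ converges in probability, locally uniformly on $\mathbb R^n\times[0,\infty)$, to the viscosity solution of $\bar u_t=V(D\bar u)$, $\bar u(\cdot,0)=\varphi$.*
3. *If $a<\min\{V(p),0\}$ and $b>\max\{V(p),0\}$, then $at\le v_p(x,t)\le bt$ for all $|x|\le t$, with probability at least $1-Ce^{-ct}$.*
4. *In case (EW), $V(p)$ lies between $0$ and $F:=\mathbb Ef(0,0)$, and $V(p)\to F$ as $|p|\to\infty$.*

**Theorem 2.** *There is a stationary, mixing, $1$-Lipschitz random field $f:\mathbb R^2\to[-1,0]$ with the following property. If $u_t+|u_x|=f(x,u)$ and $u(\cdot,0)=0$, then $u(0,t)/t$ does not converge in law.*

### 1.2. Previous results

*Periodic media.* Imbert and Monneau [16] homogenized first-order equations that are periodic in $u/\varepsilon$; see also Barles [3]. Mitake, Ni and Tran [18] obtained the optimal rate for convex $H$. Dirr and Yip [10] studied pinning and propagation for the periodic Edwards–Wilkinson equation. For viscous equations depending on $u/\varepsilon$, see also Jin [17].

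*The random Edwards–Wilkinson equation.* Known results concern pinning and bounds on the speed. Dirr, Dondl and Scheutzow [9] proved pinning for small forces. Coville, Dirr and Luckhaus [7] excluded it for large forces when $n=1$. Dondl and Scheutzow proved positive lower bounds on the speed for large forces, for $n=1$ [11] and for a lattice model in all dimensions [12]. Bodineau and Teixeira [6] proved a ballisticity criterion for discrete models, and a pinned-or-ballistic dichotomy for one class of them. A recent survey is in [15, §2].

*Existence of a speed in random media.* The closest results concern forced mean curvature flow, of which (EW) is the usual graph approximation. Armstrong and Cardaliaguet [1] assume strongly positive forcing. Feldman [13] assumes positive forcing in the plane, and raises the question of homogenization down to the depinning transition. Fischer and Ingmanns [14, 15] allow sign-changing forcing. They assume isotropy and an effective minimum speed, and obtain homogenization for almost every larger force. When $H$ is convex and independent of $u$, ergodicity suffices [20, 21].

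*What is new.* To my knowledge, Theorem 1 is the first proof that the velocity exists at all forces for (EW) or (KPZ). It is also, to my knowledge, the first random counterpart of the Imbert–Monneau theorem without a sign condition. It assumes no positivity, ballisticity or isotropy, and has no exceptional set of forces. Theorem 2 shows that the theorem of [20, 21] does not extend to Hamiltonians depending on $u/\varepsilon$.

We do not prove almost sure convergence or a rate. Unlike [7, 11, 12], we require bounded obstacles. We do not decide whether zero velocity implies pinning, and we do not treat mean curvature flow.

### 1.3. Method

Ni, Wang and Yan [19], extending [22], represent solutions of convex coercive equations $u_t+H(x,u,Du)=0$ by the implicit formula
$$u(x,t)=\inf_{\xi(t)=x}\Big\{\varphi(\xi(0))+\int_0^tL\big(\xi(s),u(\xi(s),s),\dot\xi(s)\big)\,ds\Big\}. \tag{1.2}$$
This requires no monotonicity in $u$. Along a minimizer the value of $u$ obeys a closed equation, so the minimizer determines a path in $(x,u)$-space.

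Our equations are mostly viscous or nonconvex, so (1.2) does not apply to them. However, on large scales their solutions are bounded below by a discrete formula of the same form, namely (4.2). If the interface is descending, the paths in that formula cross many independent layers of the medium. Counting these paths shows that the leading edge of the interface has a velocity (§4).

It remains to show that the rest of the interface keeps up. For (KPZ) and (HJ) this follows from coercivity (§5). For (EW) we show that steep interfaces average out the disorder, and this replaces coercivity (§6).

The strategy of showing that two extremal speeds coincide, because occasional delays would improve one of them, comes from Blondel, Hilário and Teixeira [5] on one-dimensional random walks. Section 7 follows Barles and Souganidis [4]. The construction in §8 adapts that of Ziliotto [23].

## 2. Basic properties

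In case (KPZ) we assume $\lambda>0$, replacing $u$ by $-u$ if necessary.

We use the standard existence, comparison and stability theory for solutions of at most linear growth; see [8]. In case (HJ), solutions are Lipschitz on bounded time intervals, by the bound $|u_t|\le Ce^{Kt}$ and coercivity. In case (KPZ), $Z=e^{-\lambda u}$ solves
$$Z_t-\Delta Z=-\lambda Zf(x,-\lambda^{-1}\log Z), \tag{2.1}$$
whose right side is globally Lipschitz in $Z$.

Let $S_t^\varepsilon\varphi=u^\varepsilon(\cdot,t)$ and $S_t=S^1_t$. The two are related by scaling $x,t,u$ by $\varepsilon$. Put $Q_r(y)=y+[-r,r]^n$, $Q_r=Q_r(0)$ and $\langle x\rangle=(1+|x|^2)^{1/2}$. Euclidean balls are denoted by $B_r(y)$.

**Lemma 2.1.** *For each $L\ge1$ there is a deterministic $A=A_L\ge1$ such that the following hold for $L$-Lipschitz $\varphi,\psi$.*

- **(a)** *If $S_s\varphi\ge\psi$, then $S_{s+t}\varphi\ge S_t\psi$. The same holds with $\le$.*
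- **(b)** *$|S_t\varphi-\varphi|\le A\max\{t,1\}$.*
- **(c)** *If $t\ge1$ and $\varphi\ge\psi$ on $Q_{At}(x)$, then $S_t\varphi(x)\ge S_t\psi(x)-A$.*
- **(d)** *If $|p|\le L$, $h\in\mathbb R$ and $r\ge1$, then $S_r(\ell_p+h)$ is measurable with respect to $\mathcal F(\{|u-p\cdot x-h|\le Ar\})$.*

*Proof.* Part (a) is the comparison principle. For (b), mollify $\varphi$ at scale one to obtain $\tilde\varphi$, and use the barriers $\tilde\varphi\pm(L+Ct)$.

For (c), take $x=0$, so that $\psi(z)-\varphi(z)\le2L(|z|-At)_+$. The constants $C$ below do not depend on $A$, which we enlarge as needed.

Suppose first that $H$ is $K$-Lipschitz in $p$. This includes (EW). Put
$$\Phi(z,s)=2L\exp\big(\langle z\rangle-At+(2K+n+1)s\big).$$
Then $S_s\varphi+\Phi$ is a supersolution. It lies above $S_s\psi$ initially and near spatial infinity, hence everywhere. For large $A$ we have $\Phi(0,t)\le A$.

In case (KPZ), let $Z_1=e^{-\lambda S_s\varphi}$ and $Z_2=e^{-\lambda S_s\psi}$. The maximum principle for (2.1) gives
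$$(Z_1-Z_2)(z,s)\le\exp\big(-\lambda\psi(0)+(\lambda L+1)\langle z\rangle-At+Cs\big).$$
By (b), $Z_2(0,t)\ge\exp(-\lambda\psi(0)-Ct)$. Hence $Z_1(0,t)\le2Z_2(0,t)$ for large $A$.

In the convex case of (HJ), $S_t$ commutes with minima. Indeed, the minimum of two Lipschitz solutions is a supersolution that solves the equation almost everywhere, so by convexity it is a solution. Put $\chi(z)=\psi(z)+2L(At-|z|)$. Then $\varphi\ge\min\{\psi,\chi\}$. By (b), $S_t\chi(0)\ge\psi(0)+2LAt-Ct\ge S_t\psi(0)$ for large $A$. This proves (c).

For (d), let $\pi(x,u)$ be the point of $[p\cdot x+h-Ar,\ p\cdot x+h+Ar]$ nearest to $u$. By (b) and uniqueness, replacing $H(x,u,\cdot)$ by $H(x,\pi(x,u),\cdot)$ does not change the solution up to time $r$. By stability, the solution is a measurable function of the modified Hamiltonian. ∎

The *reflected* evolution $\varphi\mapsto-S_t(-\varphi)$ has the same four properties in the reflected medium. Sections 3 and 4 use only these properties, (P1) and (P2). Their results therefore also apply to the reflected evolution.

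## 3. Lower and upper velocities

For an affine function $\ell$, set
$$X_r(y,\ell)=\min_{Q_r(y)}(S_r\ell-\ell),\qquad X_r^p=X_r(0,\ell_p).$$
By (P1), $X_r(y,\ell)$ has the law of $X_r^{D\ell}$, and $v_p$ is stationary in $x$. Define, with limits taken as $r\to\infty$,
$$m(p)=\sup\{a:\mathbb P(X^p_r<ar)\to0\},\qquad M(p)=\inf\Big\{a:\mathbb P\Big(\max_{Q_r}v_p(\cdot,r)>ar\Big)\to0\Big\}.$$
Then $-A_L\le m(p)\le M(p)\le A_L$ for $|p|\le L$. Our main task is to prove that $m=M$.

By stationarity and a finite covering, $Q_r$ can be replaced in these definitions by $Q_{\rho r}$, for any fixed $\rho>0$.

For random functions on $\mathbb R^n$, write $g^\varepsilon\gtrsim h^\varepsilon$ if, as $\varepsilon\to0$,
$$\mathbb P\Big(\min_{Q_k}(g^\varepsilon-h^\varepsilon)<-\gamma\Big)\to0\qquad\text{for all }k,\gamma>0.$$
We say that this holds *on* events $E^\varepsilon$ if the probabilities tend to zero after intersecting with $E^\varepsilon$. For affine $\ell$ and $t>0$, the definition of $m$ gives
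$$S^\varepsilon_t\ell\gtrsim\ell+t\,m(D\ell). \tag{3.1}$$

**Lemma 3.1.** *Let $\varphi,\psi,\chi$ be deterministic Lipschitz functions.*

1. *Suppose $S^\varepsilon_s\varphi\gtrsim\psi$ on $E^\varepsilon$. Then $S^\varepsilon_{s+t}\varphi\gtrsim S_t^\varepsilon(\psi-\gamma)$ on $E^\varepsilon$, for all $t,\gamma>0$. If also $S^\varepsilon_t\psi\gtrsim\chi$, then $S^\varepsilon_{s+t}\varphi\gtrsim\chi$ on $E^\varepsilon$.*
2. *The function $m$ is locally Lipschitz.*
3. *Let $\zeta\in C^2(\mathbb R^n\times[s,T])$ be deterministic, with bounded first and second derivatives. If $\zeta_t\le m(D\zeta)$, then $S^\varepsilon_{T-s}\zeta(\cdot,s)\gtrsim\zeta(\cdot,T)$.*

*Proof.* (1) By Lemma 2.1(b), $\psi-S_s^\varepsilon\varphi\le C(1+|x|_\infty)$. Thus, if $k\ge1$ and $S_s^\varepsilon\varphi\ge\psi-\gamma$ on $Q_{2k}$, then
$$S_s^\varepsilon\varphi\ge\psi-\gamma-4C(|x|_\infty-k)_+\quad\text{on }\mathbb R^n.$$
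The right side has a Lipschitz constant independent of $k$. Lemma 2.1(a),(c) give $S^\varepsilon_{s+t}\varphi\ge S^\varepsilon_t(\psi-\gamma)-A\varepsilon$ on $Q_{k-At}$. This proves the first claim. The second follows because $S_t^\varepsilon(\psi-\gamma)$ has the law of $S_t^\varepsilon\psi-\gamma$.

(2) Let $|p|,|p'|\le L$ and $h=\sqrt n(A+1)|p-p'|$. Then $\ell_p\le\ell_{p'}+h$ on $Q_{A+1}$, so
$$S^\varepsilon_1\ell_p-\ell_p\le\big[S_1^\varepsilon(\ell_{p'}+h)-(\ell_{p'}+h)\big]+2h+A\varepsilon\quad\text{on }Q_1. \tag{3.2}$$
Hence $m(p)\le m(p')+2h$.

(3) Let $\ell$ be the tangent plane of $\zeta(\cdot,t)$ at $y$. It differs from $\zeta(\cdot,t)$ by at most $C\tau^2$ on $Q_{(A+1)\tau}(y)$. Apply Lemma 2.1(c), (3.1) and Taylor's formula. With probability tending to one, on $Q_\tau(y)$,
$$S^\varepsilon_\tau\zeta(\cdot,t)\ge\ell+\tau m(D\zeta(y,t))-2C\tau^2\ge\zeta(\cdot,t+\tau)-C'\tau^2.$$
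So $S^\varepsilon_\tau\zeta(\cdot,t)\gtrsim\zeta(\cdot,t+\tau)-C'\tau^2$. Take $\tau=(T-s)/N$, iterate $N$ times using (1), and let $N\to\infty$. ∎

## 4. The leading edge

Fix $p$. In this section, $A=A_{|p|+1}$ and $W=2A+|p|+1$. Lemma 2.1(d) and (P2) give the following fact.

**(I)** *If $r\ge1$ and the numbers $\mu_j$ are pairwise more than $W$ apart, then the functions $S_r(\ell_p+r\mu_j)$ are mutually independent.*

### 4.1. A coarse-grained implicit Lax–Oleinik formula

It is essential in the next proposition that $q_0$ does not depend on $\delta$.

**Proposition 4.1.** *Let $\alpha\in(0,1)$. There is $q_0>0$, and for each $\delta\in(0,\frac12)$ there is $q_1>0$, with the following property. Suppose that $a\ge-A$, that $a+4\delta\le-\alpha$, and that for some $r\ge A/\delta$,*
$$\mathbb P(X^p_r<(a+5\delta)r)\le q_0,\qquad\mathbb P(X_r^p<(a-\delta)r)\le q_1. \tag{4.1}$$
*Then there are $C,c>0$ such that $\mathbb P(X_t^p<(a+\delta/2)t)\le Ce^{-ct}$ for all $t>0$.*

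*Proof.* **Step 1: the formula.** Put
$$g_1=a+4\delta,\qquad g_2=a-2\delta,\qquad g_3=-2A,$$
so that $g_3<g_2<g_1\le-\alpha$. For $z\in\mathbb Z^n$ and $\mu\in\mathbb R$, let $g(z,\mu)$ be the largest $g_i$ such that
$$rg_i\le X_r(rz,\ell_p+r\mu)-A.$$
By Lemma 2.1(b), $g_3$ always qualifies. By (4.1), for deterministic $(z,\mu)$,
$$\mathbb P(g(z,\mu)=g_2)\le q_0,\qquad\mathbb P(g(z,\mu)=g_3)\le q_1.$$

Let $\kappa(z)=(|z|_\infty-A-2)_+$. Starting from $h_0=0$, define
$$\mu_k(z)=\min_{z'\in\mathbb Z^n}\{h_{k-1}(z')+\kappa(z-z')\},\qquad h_k(z)=\mu_k(z)+g(z,\mu_k(z)).$$
The minima exist because each $h_k$ is bounded. Unwinding the recursion gives the analogue of (1.2):
$$h_k(z)=\min_{z_0,\dots,z_k=z}\ \sum_{j=1}^k\Big[\kappa(z_j-z_{j-1})+g\big(z_j,\mu_j(z_j)\big)\Big]. \tag{4.2}$$

We claim that
$$v_p(\cdot,kr)\ge rh_k(z)\quad\text{on }Q_r(rz),\text{ for all }k,z. \tag{4.3}$$
This is clear for $k=0$. Assume it for $k-1$, and put
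$$\psi(x)=\ell_p(x)+r\mu_k(z)-\big(|x-rz|_\infty-(A+1)r\big)_+.$$
On each cube $Q_r(rz')$ we have $\psi-\ell_p\le r\mu_k(z)-r\kappa(z-z')\le rh_{k-1}(z')$. So $\psi\le S_{(k-1)r}\ell_p$ everywhere. By Lemma 2.1(a),(c), on $Q_r(rz)$,
$$S_{kr}\ell_p\ge S_r\psi\ge S_r(\ell_p+r\mu_k(z))-A\ge\ell_p+rh_k(z).$$
This proves (4.3). Using Lemma 2.1(b) in place of (c), we also obtain
$$v_p(\cdot,t)\ge rh_k(z)-Ar\quad\text{on }Q_r(rz),\qquad(k-1)r\le t\le kr. \tag{4.4}$$

**Step 2: counting paths.** Fix $k$ and $z$. A *word* consists of sites $z_0,\dots,z_k=z$ and types $i_1,\dots,i_k\in\{1,2,3\}$. A word determines nonrandom heights
$$\hat h_0=0,\qquad\hat\mu_j=\hat h_{j-1}+\kappa(z_j-z_{j-1}),\qquad\hat h_j=\hat\mu_j+g_{i_j}.$$
Call the word *realized* if $g(z_j,\hat\mu_j)=g_{i_j}$ for all $j$. Call it *low* if $\hat h_k<(a+\delta)k$. If $h_k(z)<(a+\delta)k$, then tracing the minimizers in the recursion backward produces a realized low word.

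A low word has $\sum_j\kappa(z_j-z_{j-1})\le2Ak$, and hence $\sum_j|z_j-z_{j-1}|_\infty\le(3A+2)k$. So there are at most $\Gamma^k$ low words, where
$$\Gamma=3e^{3A+2}\sum_{z'\in\mathbb Z^n}e^{-|z'|_\infty}.$$

Fix a low word. The intervals $[\hat h_j,\hat\mu_j]$ contain all its descents, so they cover $[\hat h_k,0]$. Choose a minimal subcover, indexed by $J$. Let $k_2$ and $k_3$ count the indices in $J$ of types 2 and 3. Comparing lengths,
$$(|g_1|+3\delta)k<\sum_{j\in J}|g_{i_j}|\le|g_1|k+6\delta k_2+2Ak_3.$$
Therefore $k_2\ge k/3$ or $k_3\ge\delta k/(2A)$.

No point belongs to three intervals of a minimal cover, and our intervals have length at least $\alpha$. So any interval of length $\alpha$ contains $\hat\mu_j$ for at most two indices $j\in J$. From any subset of $J$ we can therefore select a fraction at least $\beta=(4W/\alpha+2)^{-1}$ whose heights $\hat\mu_j$ are pairwise more than $W$ apart. By (I), the word is realized with probability at most
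$$\max\big\{q_0^{\beta k/3},\ q_1^{\beta\delta k/(2A)}\big\}.$$

Choose $q_0=(2\Gamma)^{-3/\beta}$ and $q_1=(2\Gamma)^{-2A/(\beta\delta)}$. Then $\mathbb P(h_k(z)<(a+\delta)k)\le2^{-k}$. The proposition follows from (4.4) and a union bound over $|z|_\infty\le k$. ∎

If $-A\le a<\min\{m(p),0\}$, the proposition applies with small $\delta,\alpha$ and large $r$. The case $a<-A$ is trivial. Hence
$$\mathbb P(X_t^p<at)\le Ce^{-ct}\qquad\text{for every }a<\min\{m(p),0\}. \tag{4.5}$$

### 4.2. The leading edge has a velocity

**Proposition 4.2.** *Let $\rho>0$. If $m(p)<0$, then $t^{-1}\min_{Q_{\rho t}}v_p(\cdot,t)\to m(p)$ in probability. If $M(p)>0$, then $t^{-1}\max_{Q_{\rho t}}v_p(\cdot,t)\to M(p)$ in probability.*

*Proof.* By reflection, it suffices to prove the first statement. The lower bound is (3.1). For the upper bound we may take $\rho\le1$. By Lemma 3.1(2), Rademacher's theorem and (3.2), we may also assume that $m$ is differentiable at $p$.

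Write $\ell=\ell_p$, $a=m(p)$ and $b=Dm(p)$. Suppose that the upper bound fails. Then for some $\eta\in(0,1)$ and along a sequence $\varepsilon\to0$,
$$\mathbb P\big(S_1^\varepsilon\ell\ge\ell+a+\eta\text{ on }Q_\rho\big)\ge\eta. \tag{4.6}$$
We work along this sequence and verify (4.1).

Take $q_0$ from Proposition 4.1 with $\alpha=\frac12\min\{|a|,1\}$. Choose $\tau\ge1$ with $\tau|a|>W$. Put $t_k=k\tau$ for $1\le k\le N$, and $T=(N+2)\tau$. Cover $Q_T$ by at most $(CT/\rho)^n$ cubes $Q_{\rho/2}(y)$. Fix $N$ so large that
$$(CT/\rho)^n(1-\eta)^N\le q_0/2.$$

Take a smooth $\chi$ with $\mathbf 1_{Q_{\rho/2}}\le\chi\le\mathbf 1_{Q_\rho}$. For each center $y$ of the covering, define
$$\zeta(x,t)=\ell(x)+at+\gamma\chi\big(x-y+b(t-T)\big)-\frac{\gamma t}{2T}.$$
Differentiability of $m$ at $p$ gives $m(D\zeta)-\zeta_t=\gamma/(2T)+o(\gamma)$, uniformly in $x,t,y$. Fix $\gamma\in(0,\eta/2)$ so small that $\zeta_t\le m(D\zeta)$.

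For $1\le k\le N$, let $E_k^\varepsilon$ be the event
$$S_1^\varepsilon(\ell+at_k-\eta/2)\ge\ell+a(t_k+1)+\eta/2\quad\text{on }Q_\rho\big(y+b(T-t_k-1)\big).$$
By (4.6) and (P1), each of these events has probability at least $\eta$. For fixed $y$ they are independent, by (I).

By (3.1) and Lemma 3.1(1),
$$S^\varepsilon_{t_k+1}\ell\gtrsim S_1^\varepsilon(\ell+at_k-\eta/2)\qquad\text{and}\qquad S^\varepsilon_{t_k+1}\ell\gtrsim\ell+a(t_k+1).$$
Use the first relation on the cube appearing in $E_k^\varepsilon$, and the second outside it. This gives $S^\varepsilon_{t_k+1}\ell\gtrsim\zeta(\cdot,t_k+1)$ on $E_k^\varepsilon$. Lemma 3.1(1),(3) then give
$$S^\varepsilon_T\ell\gtrsim\zeta(\cdot,T)\quad\text{on }E_k^\varepsilon.$$

On $Q_{\rho/2}(y)$ we have $\zeta(\cdot,T)=\ell+aT+\gamma/2$. The probability that none of the $N$ events occurs is at most $(1-\eta)^N$. Summing over $y$,
$$\limsup_{\varepsilon\to0}\ \mathbb P\Big(\min_{Q_T}(S_T^\varepsilon\ell-\ell)<aT+\gamma/4\Big)\le q_0/2.$$

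Set $\delta=\min\{\gamma/(20T),|a|/8\}$ and $r=T/\varepsilon$. For small $\varepsilon$, the first inequality in (4.1) now holds. The second holds because $a=m(p)$. Proposition 4.1 gives $m(p)\ge a+\delta/2$, a contradiction. ∎

## 5. Proof that $m=M$ for (KPZ) and (HJ)

**Lemma 5.1.** *Fix $p$. There is $C$ such that, for each $s\in(0,1)$, some deterministic $\rho>0$ satisfies*
$$\max_{Q_{\rho R}}v_p(\cdot,(1+s)R)\le\min_{Q_{\rho R}}v_p(\cdot,R)+CsR\qquad\text{for all }R\ge2/s.$$

*Proof.* Write $v=v_p$.

In case (KPZ), (2.1) is a linear heat equation for $Z>0$ with a potential bounded by $\lambda K$. The parabolic Harnack inequality [2] gives $Z(y,t)\le CZ(x,t')$ whenever $t\ge1$, $|x-y|\le1$ and $1\le t'-t\le2$. Chain $\lfloor sR\rfloor$ such inequalities and take logarithms. This gives
$$v(x,(1+s)R)\le v(y,R)+CsR\qquad\text{for }|x-y|\le sR/2.$$
Take $\rho=s/(4\sqrt n)$.

In case (HJ), we have $v_t\le C_0:=\max\{0,-\theta(0)\}$ and $|v(\cdot,R)|\le AR$. Choose $\Lambda\ge|p|+1$ with $\theta(\Lambda-|p|)>2A/s$. Fix $y$, and for $R\le t\le(1+s)R$ put
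$$w(x,t)=v(y,R)+C_0sR+\Lambda|x-y|+2A\Big(R-\frac{t-R}s\Big).$$
Then $w\ge v$ at $t=R$, on the line $x=y$, and near spatial infinity. For $x\ne y$, the function $\ell_p+w$ is smooth, and $w_t+H(x,h,p+Dw)>0$ for every $h\in\mathbb R$. So $v-w$ has no positive maximum. Evaluate at $t=(1+s)R$ and take $\rho=s/(2\sqrt n\Lambda)$. ∎

If $m(p)<0$, Proposition 4.2 identifies the limit of the minimum in Lemma 5.1, divided by $R$. If $M(p)>0$, it identifies the limit of the maximum. In either case,
$$(1+s)M(p)\le m(p)+Cs.$$
Letting $s\to0$ gives $m(p)=M(p)$. In the remaining case, $0\le m(p)\le M(p)\le0$.

## 6. Proof that $m=M$ for (EW)

Recall that $F=\mathbb Ef(0,0)$. We make no assumption on its sign, so every statement in this section can be reflected.

We use three elementary estimates. Their constants depend only on $n$ and $K$, and in particular not on $p$. First, Duhamel's formula gives
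$$|v_p|\le Kt,\qquad|Dv_p|\le C\sqrt t,\qquad|v_p(x,t+s)-v_p(x,t)|\le C\sqrt{s(t+s)}. \tag{6.1}$$
Second, let $u_1,u_2$ solve the equation with forces $f_1,f_2$ that are $K$-Lipschitz in $u$. The maximum principle gives
$$(u_1-u_2)_+(\cdot,t)\le e^{Kt}\Big[e^{t\Delta}(u_1-u_2)_+(\cdot,0)+\int_0^te^{s\Delta}\sup_h|f_1-f_2|(\cdot,h)\,ds\Big]. \tag{6.2}$$
Third, apply Hoeffding's inequality to integrals over unit intervals, grouped by residue modulo 3. For all $y,h$ this gives
$$\mathbb P\Big(\Big|\int_0^r(f(y,h+s)-F)\,ds\Big|>r^{3/4}\Big)\le Ce^{-c\sqrt r}. \tag{6.3}$$

### 6.1. Steep interfaces move at speed close to $F$

**Lemma 6.1.** *For all large $r$ and all $|p|\ge r^2$, we have $\mathbb P(X_r^p<Fr-r^{4/5})\le e^{-r^{1/3}}$.*

*Proof.* Let $\mathcal B$ be the set of $y\in B_{r^2}(0)$ for which the event in (6.3) occurs for some integer $h$ with $|h-p\cdot y|\le Kr+1$. Then $\mathbb E|\mathcal B|\le Cr^{2n+1}e^{-c\sqrt r}$. So $|\mathcal B|\le1/r$ outside an event of probability at most $e^{-r^{1/3}}$. Assume that $|\mathcal B|\le1/r$.

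Put $u=\ell_p+v_p$ and $d=p/|p|^2$, and define
$$g(y,t)=f(y,u(y,t))-F,\qquad\bar g(y,t)=\frac1r\int_0^rg(y+sd,t)\,ds.$$
For $0\le s,t\le r$ we have $|sd|\le1/r$. By (6.1),
$$u(y+sd,t)=u(y,t)+s+O(r^{-1/2}).$$
Since $f$ is Lipschitz, it follows that $|\bar g(y,t)|\le Cr^{-1/4}$ for $y\in B_{r^2}(0)\setminus\mathcal B$.

For $x\in Q_r$, write
$$v_p(x,r)-Fr=\int_0^r\big(e^{(r-t)\Delta}g(\cdot,t)\big)(x)\,dt.$$
Replacing $g$ by $\bar g$ changes this by at most $\int_0^rCr^{-1}(r-t)^{-1/2}dt\le C$. After the replacement, $\mathcal B$ contributes at most $C(1+r|\mathcal B|)$, and the exterior of $B_{r^2}(0)$ contributes at most $C$. Thus $|v_p(x,r)-Fr|\le Cr^{3/4}$. ∎

We need a lower bound for slopes that do not grow with $r$. To obtain one, we compare solutions with a finite family of planar solutions.

A *test* at scale $r$ is a pair $(y,\ell)$, where $y\in\mathbb Z^n$ and $\ell$ is affine, with $\ell(y)\in\mathbb Z$ and $D\ell\in r^{-2}\mathbb Z^n$. Let $\mathcal T_r(p)$ be the set of tests satisfying
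$$|y|,\ \ |D\ell-p|,\ \ |\ell(y)-p\cdot y|\ \le\ r^{200}.$$
There is $\nu=\nu(n)\ge1$ such that $\#\mathcal T_r(p)\le r^\nu$ for all $p$ and all $r\ge2$.

**Lemma 6.2.** *Let $r$ be large, depending only on $n,K$. Let $w\in C^2(B_{r^2}(x))$ satisfy $|D^2w|\le r^{-4}$ and $w\le v_p(\cdot,t)$ on that ball. Suppose that $|x|$, $t$, $|w(x)|$ and $|Dw(x)|$ are at most $r^{190}$. Then some $(y,\ell)\in\mathcal T_r(p)$ satisfies*
$$|x-y|_\infty\le1,\qquad|D\ell|\ge|p+Dw(x)|,\qquad v_p(x,t+r)\ge w(x)+X_r(y,\ell)-n-3.$$

*Proof.* Put $\psi=\ell_p+w$, and let $y$ be a lattice point nearest to $x$. Obtain $D\ell$ by rounding each coordinate of $D\psi(x)$ away from zero to $r^{-2}\mathbb Z$. Choose $\ell(y)\in\mathbb Z$ so that $n+1\le\psi(x)-\ell(x)\le n+2$. Then $(y,\ell)\in\mathcal T_r(p)$.

By Taylor's formula, $\ell\le\psi\le S_t\ell_p$ on $B_{r^2}(x)$. Elsewhere, (6.1) gives $(\ell-S_t\ell_p)(z)\le r^{200}(1+|z-x|)$. By (6.2) and the Gaussian tail bound,
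$$S_r\ell(x)-S_{t+r}\ell_p(x)\le Ce^{Kr-cr^3}\le1.$$
Since $S_r\ell(x)\ge\ell(x)+X_r(y,\ell)$, the lemma follows. ∎

**Lemma 6.3.** *For each $\delta>0$ there is an integer $r_0\ge2$ such that, with $r_k=r_0^{9^k}$ and $\Lambda=r_0^2$,*
$$\mathbb P\big(X^p_{r_k}<(F-\delta)r_k\big)\le r_k^{-2\nu}\qquad\text{for all }k\ge0\text{ and }|p|\ge\Lambda.$$

*Proof.* We may assume $\delta<1$. Put $a_0=F-r_0^{-1/5}$ and $a_{k+1}=a_k-C_1/r_k$, where $C_1=C_1(n)$ is chosen below. For large $r_0$, every $a_k$ exceeds $F-\delta$. We prove by induction that
$$\mathbb P(X^p_{r_k}<a_kr_k)\le r_k^{-2\nu}\qquad\text{for all }|p|\ge\Lambda. \tag{6.4}$$
Lemma 6.1 gives the case $k=0$.

Assume (6.4), write $r=r_k$, and fix $|p|\ge\Lambda$. Call $(y,\ell)\in\mathcal T_r(p)$ *bad* if
$$|D\ell|\ge\Lambda\qquad\text{and}\qquad X_r(y,\ell)<a_kr-2.$$

We first show that bad tests occur near few points. Define $\tilde X_r(y,\ell)$ in the same way as $X_r(y,\ell)$, but with the force
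$$f(z,u)\min\{1,(r^2+1-|z-y|)_+\}.$$
By (6.2), $|\tilde X_r-X_r|\le1$. A bad test therefore has $\tilde X_r<a_kr-1$, and this event has probability at most $r^{-2\nu}$ by (6.4). By (P2), such events are independent when their base points $y$ are pairwise more than $3r^2$ apart.

Hence the probability of finding 19 bad tests separated in this way is at most $r^{-19\nu}$. By Lemma 6.1, the probability of finding a bad test with $|D\ell|\ge r^2$ is at most $r^\nu e^{-r^{1/3}}$. The sum of these bounds is at most $r^{-18\nu}=r_{k+1}^{-2\nu}$.

Suppose that neither event occurs. Then there are points $y_1,\dots,y_j$, with $j\le18$, such that every bad base point is within distance $3r^2$ of one of them. We build a barrier that is very steep near these points. Choose $\Theta\in C^2(\mathbb R)$ with
$$-Cr^8\le\Theta\le0,\qquad0\le\Theta'\le r^2,\qquad|\Theta''|\le r^{-4}/18,\qquad\Theta'=r^2\text{ on }[-4r^2,4r^2].$$
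With $e=p/|p|$, put
$$w(x)=\sum_{l=1}^j\Theta\big(e\cdot(x-y_l)\big).$$
Then $w\le0$ and $|D^2w|\le r^{-4}$. Moreover $|p+Dw|\ge\Lambda$ everywhere, and $|p+Dw|\ge r^2$ within distance $4r^2$ of each $y_l$. So when Lemma 6.2 is applied to $w$ plus a constant, the test it supplies is never bad.

By induction on $i$, we obtain
$$v_p(\cdot,ir)\ge w+i(a_kr-n-5)\quad\text{on }Q_{2r^{10}-ir^2},\qquad0\le i\le r^8.$$
At $i=r^8$ this gives $X^p_{r^9}\ge a_kr^9-C_1r^8=a_{k+1}r^9$, for a suitable $C_1(n)$. This completes the induction. ∎

### 6.2. Fast points pull up the whole interface

**Lemma 6.4.** *Suppose that $\mathbb P(\max_{Q_{\rho t}}v_p(\cdot,t)<at)\to0$ as $t\to\infty$, for every $\rho>0$. Then $m(p)\ge\min\{a,F\}$.*

*Proof.* Write $v=v_p$ and fix $b<\min\{a,F\}$. Apply Lemma 6.3 with $\delta=(F-b)/2$. Put $\Lambda'=\Lambda+|p|$ and $C_2=K+|b|$.

Let $s=1/N$ for an integer $N$. Put $c_t=bt-C_3\sqrt s$, where $C_3\ge C_2$ is a large constant depending only on $n,K,b$. We show that
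$$S^\varepsilon_t\ell_p\gtrsim\ell_p+c_t\qquad\text{for }t=s,2s,\dots,1. \tag{6.5}$$
At $t=1$ this gives $m(p)\ge b-C_3\sqrt s$. The lemma then follows by letting $N\to\infty$ and $b\uparrow\min\{a,F\}$.

For $t=s$, (6.5) follows from (6.1). Assume it for some $t\le1-s$. Put $R=1/\varepsilon$, and choose $r=r_k$ with $r^{20}\le R<r^{180}$. Fix $\gamma\in(0,1)$ and put $\rho=\gamma/(2\sqrt n\Lambda')$. With probability tending to one, the following all hold:

- **(i)** $v(y_*,tR)\ge atR$ for some $y_*\in Q_{\rho R}$.
- **(ii)** $v(\cdot,tR)\ge(c_t-\gamma)R$ on $Q_{(C_2+1)R}$.
- **(iii)** $X_r(y,\ell)\ge(F-\delta)r$ for every $(y,\ell)\in\mathcal T_r(p)$ with $|D\ell|\ge\Lambda$.

Consider the rising cones
$$w_i(x)=(c_t-\gamma)R+bir-\Lambda'|x-y_*|.$$
We claim that on this event, for large $R$,
$$v(\cdot,tR+ir)\ge w_i\quad\text{on }\mathbb R^n,\qquad0\le ir\le sR.$$
We use induction on $i$ and consider three regions.

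If $|x-y_*|\ge C_2R$, then $w_i(x)\le-KR$, so the inequality follows from (6.1).

If $|x-y_*|\le r^7$, note that $r^7=o(\sqrt R)$. By (i) and (6.1),
$$v(x,tR+ir)\ge(at-C\sqrt s)R-o(R).$$
This is at least $w_i(x)$ when $C_3$ is large enough.

In the remaining region, the case $i=0$ is (ii). For the inductive step, $|D^2w_i|\le2\Lambda'r^{-7}\le r^{-4}$ on $B_{r^2}(x)$, and $|p+Dw_i(x)|\ge\Lambda$. The size conditions in Lemma 6.2 hold because $R<r^{180}$. That lemma and (iii) give
$$v(x,tR+(i+1)r)\ge w_i(x)+(F-\delta)r-n-3\ge w_{i+1}(x).$$
This proves the claim.

Take $i=\lfloor sR/r\rfloor$ and use (6.1) for the remaining time, which is less than $r$. With probability tending to one,
$$v(\cdot,(t+s)R)\ge(c_{t+s}-3\gamma)R\quad\text{on }Q_{\rho R}.$$
By stationarity and a finite covering, the same holds on $Q_{LR}$ for each fixed $L$. Since $\gamma$ is arbitrary, (6.5) holds at $t+s$. ∎

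### 6.3. An energy bound

**Lemma 6.5.** *For every $p$, we have $M(p)\le\max\{F,0\}$.*

*Proof.* Let $a>\max\{F,0\}$ and $\rho>0$, and write $v=v_p$. By the reflection of Lemma 6.4, it suffices to show that
$$\mathbb P\Big(\min_{Q_{\rho R}}v(\cdot,R)>aR\Big)\to0. \tag{6.6}$$

Let $\chi(x)=\chi_0(x/R)$, where $\chi_0$ is smooth, supported in $Q_\rho$, and satisfies $\int\chi_0^2=1$. Multiply the equation for $v$ by $\chi^2v_t$ and integrate over $\mathbb R^n\times(0,R)$:
$$\iint\chi^2v_t^2+\frac12\int\chi^2|Dv(\cdot,R)|^2=\int\chi^2\int_0^{v(x,R)}f(x,p\cdot x+h)\,dh\,dx-2\iint\chi v_t\,D\chi\cdot Dv.$$
Choose $\gamma\in(0,1)$ with $(1-\gamma)a>F$. By (6.1) and Young's inequality, the last term is at most $\gamma\iint\chi^2v_t^2+CR^n$.

Put $Y=v(\cdot,R)/R$ and
$$e_R(x)=\frac1R\sup_{|k|\le KR}\Big|\int_0^k\big(f(x,p\cdot x+h)-F\big)\,dh\Big|.$$
The expectation $\mathbb Ee_R(x)$ does not depend on $x$. It tends to zero by the law of large numbers and bounded convergence. Since $\int_0^Rv_t^2\,dt\ge RY^2$, we obtain
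$$\int\chi^2\,Y\big((1-\gamma)Y-F\big)\le\int\chi^2e_R+CR^{n-1}.$$
On the event in (6.6), the left side is at least $a((1-\gamma)a-F)R^n$. The right side is nonnegative and has expectation $o(R^n)$. Markov's inequality proves (6.6). ∎

We can now conclude. If $M(p)>0$, then Proposition 4.2 and Lemma 6.4 give $m(p)\ge\min\{M(p),F\}$. By Lemma 6.5, this minimum is $M(p)$. The case $m(p)<0$ follows by reflection. Otherwise $m(p)=M(p)=0$.

## 7. Proof of Theorem 1

Set $V=m=M$. This function is locally Lipschitz by Lemma 3.1.

Part 1 follows from the definitions of $m$ and $M$. Convergence in $L^q$ follows from the deterministic bound in Lemma 2.1(b). Part 3 is (4.5) and its reflection. Part 4 follows from Part 1, Lemmas 6.3 and 6.5, and their reflections.

It remains to prove Part 2. By (3.1) and its reflection, for every affine $\ell$ and every $\tau>0$,
$$S^\varepsilon_\tau\ell\to\ell+\tau V(D\ell)\quad\text{locally uniformly, in probability.} \tag{7.1}$$
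Every sequence $\varepsilon\to0$ has a subsequence along which (7.1) holds almost surely, simultaneously for all rational $\tau$ and all $\ell$ with rational coefficients. It suffices to prove that $u^\varepsilon\to\bar u$ locally uniformly for each such realization.

Let $u_*$ and $u^*$ be the lower and upper half-relaxed limits of $u^\varepsilon$. By Lemma 2.1(b), both differ from $\varphi$ by at most $Ct$. We show that $u_*$ is a supersolution of $u_t=V(Du)$.

Let a smooth $\zeta$ touch $u_*$ from below at $(x_0,t_0)$, where $t_0>0$. Along a further subsequence, choose $(x_\varepsilon,t_\varepsilon)\to(x_0,t_0)$ with $u^\varepsilon(x_\varepsilon,t_\varepsilon)\to\zeta(x_0,t_0)$. There is $\rho>0$ such that, for each small rational $\tau>0$ and all small $\varepsilon$,
$$u^\varepsilon(\cdot,t_\varepsilon-\tau)\ge\zeta(\cdot,t_0-\tau)-\tau^2\quad\text{on }Q_{2\rho}(x_0).$$
Also $u^\varepsilon(\cdot,t_\varepsilon-\tau)\ge\varphi-C$ everywhere.

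Interpolate between these two lower bounds with a fixed cutoff. This gives a function $\psi\le u^\varepsilon(\cdot,t_\varepsilon-\tau)$ that equals $\zeta(\cdot,t_0-\tau)-\tau^2$ on $Q_\rho(x_0)$. Its Lipschitz constant is bounded independently of $\tau$ and $\varepsilon$. Choose an affine $\ell$ with rational coefficients such that
$$|D\ell-D\zeta(x_0,t_0)|\le C\tau,\qquad\psi-C\tau^2\le\ell\le\psi\quad\text{on }Q_{(A+1)\tau}(x_0).$$
Lemma 2.1(a),(c) give $u^\varepsilon(x_\varepsilon,t_\varepsilon)\ge S^\varepsilon_\tau\ell(x_\varepsilon)-A\varepsilon$. By (7.1),
$$\zeta(x_0,t_0)\ge\zeta(x_0,t_0-\tau)+\tau V(D\ell)-C\tau^2.$$
Divide by $\tau$ and let $\tau\to0$. We obtain $\zeta_t\ge V(D\zeta)$ at $(x_0,t_0)$.

In the same way, $u^*$ is a subsolution. Comparison with the Lipschitz solution $\bar u$ gives $u^*\le\bar u\le u_*$. Hence $u^\varepsilon\to\bar u$ locally uniformly. ∎

## 8. Proof of Theorem 2

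**The medium.** For $j\ge1$, let $R_j=2^{j^2}$. Take independent Poisson processes $\Pi_j$ in the $(x,u)$-plane, with intensities $jR_j^{-2}$. Let $\Gamma_j$ be the union of the segments of length $6R_j$ centered at the points of $\Pi_j$. The segments are vertical for odd $j$ and horizontal for even $j$.

Put $s_j=-1$ for odd $j$ and $s_j=0$ for even $j$. Define
$$\chi_j=\big(1-2^{-j}\operatorname{dist}(\cdot,\Gamma_j)\big)_+,\qquad f_0=0,\qquad f_j=(1-\chi_j)f_{j-1}+\chi_js_j.$$
Then $-1\le f_j\le0$ and $\operatorname{Lip}f_j\le\sum_{i\le j}2^{-i}\le1$. For $\rho\le R_i$,
$$\mathbb P\big(\chi_i\not\equiv0\text{ on }[-\rho,\rho]^2\big)\le Ci(\rho+2^i)/R_i. \tag{8.1}$$
By the Borel–Cantelli lemma, the sequence $f_j$ is almost surely eventually constant in $j$ on each bounded set. Its limit $f$ is a translation-equivariant function of independent Poisson processes. It is therefore stationary and mixing.

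Write $R=R_j$. With probability $1-e^{-j/100}$, the process $\Pi_j$ has a point $(y,h)$ in $[-R/10,0]^2$. By (8.1), with probability tending to one, all $\chi_i$ with $i>j$ vanish on $[-2R,2R]^2$. Suppose that both events occur. Then the segment centered at $(y,h)$ crosses this square, and $f=s_j$ on the part of the segment inside the square.

**The solution.** We have $-t\le u\le0$. The implicit formula (1.2) reads
$$u(0,R)=\min\Big\{\int_0^Rf\big(\xi(s),u(\xi(s),s)\big)\,ds:\ \xi(R)=0,\ |\dot\xi|\le1\Big\}.$$
Here it is just the classical control formula with source term $f(x,u(x,t))$.

If $j$ is odd, let $\xi$ stay at $y$ until time $R-|y|$ and then move to $0$. This gives $u(0,R)\le-9R/10$.

If $j$ is even, let $\xi$ be a minimizer. The function $U(s)=u(\xi(s),s)$ solves $\dot U=f(\xi,U)$, with $U(0)=0\ge h$. Since $|\xi|\le R$, the constant $h$ solves the same Lipschitz differential equation. Hence $u(0,R)\ge h\ge-R/10$.

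Thus, with probability tending to one, $u(0,R_j)/R_j\le-9/10$ along odd $j$, while $u(0,R_j)/R_j\ge-1/10$ along even $j$. So $u(0,t)/t$ has no limit in law. ∎
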